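# Nonlinear Diffusion in Symplectic Coupled Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a lattice of hyperbolic toral maps and classical spins with a weak local coupling that preserves Liouville measure and an extensive quantity ("energy"). The coupling may be symplectic, and the slow variables act back on the fast ones. If the tori have large enough dimension, then for almost every $C^r$ on-site potential the energy profile obeys the nonlinear heat equation in the diffusive limit, with the Green–Kubo conductivity. The map stays fixed as the system grows, and the result holds in every lattice dimension.

## 1. Symplectic Coupled Maps with a Conservation Law

### 1.1. The heat equation from deterministic dynamics

A large mechanical system whose only conserved quantity is the energy is expected to transport it according to
$$\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho),\tag{1.1}$$
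with $D$ given by the Green–Kubo formula. The problem [BLR] is to derive (1.1) from a fixed, local, interacting dynamics that preserves Liouville measure, with an extensive amount of energy and without noise.

The derivations known to us give up one of these requirements. In the Lorentz gas [BS] and in Lefevere's random lattice gas [Le] the particles do not interact. The results for hard spheres [BGS, DHM] concern vanishing density. Dolgopyat and Liverani [DL] obtain a stochastic energy exchange from finitely many geodesic flows as their coupling tends to zero. Canestrari, Liverani and Olla [CLO] obtain the linear heat equation for the mean energy of a harmonic chain of length $N$, driven by an external chaotic field whose time scale is at most $N^{-\alpha}$, $\alpha>6$.

Bricmont and Kupiainen [BK] proposed coupled map lattices with a conserved energy as a setting for this problem, and proved diffusion at fixed coupling. In their theorem the total energy is finite, so the limit equation is linear. The chaotic variables do not feel the energies, and the averaged dynamics is assumed to be diffusive already. Here we remove these three restrictions for Liouville preserving couplings, at the price of a genericity assumption on the on-site map.

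We use that a generic potential has structure on arbitrarily small scales. Until an orbit returns close to a point it has visited, the structure on one scale acts on it as an independent noise. This observation is old in the study of random media [KP, Le], and related arguments appear in work on generic diffeomorphisms [KH, Er]. It ties each system size to a stochastic dynamics whose noise vanishes as the size grows. Our main step is a renormalization group (RG) argument showing that Fourier's law passes from each of these dynamics to the next with a summable error. The first dynamics is treated by a version of Varadhan's non-gradient method [Va].

### 1.2. The lattice

Each site of $\mathbb Z^d$ carries a point $z=(\theta,s)$, with $\theta=(q,p)\in\mathbb T^m\times\mathbb T^m$ and $s\in S^2$. Its energy is $E=(1+s^3)/2$. Under the normalized Liouville measure $\mu$, the energy is uniform on $[0,1]$ and independent of $\theta$ and of the azimuth of $s$.

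Given a pair $V=(u,v)$ of functions on $\mathbb T^m$, define the symplectic maps
$$A(q,p)=(2q+p,q+p),\qquad \sigma_v(q,p)=(q+\nabla v(p),p),\qquad \sigma_u(q,p)=(q,p-\nabla u(q)).$$

### 1.3. Conservative collisions

The *even* and *odd cubes* are the sets $x+\{0,1\}^d$ and $x+\{1,2\}^d$, $x\in2\mathbb Z^d$. A *collision* is a smooth diffeomorphism $G$ of the phase space of one cube. An even *layer* applies $A\sigma_v$ at every site, then $G$ in every even cube, then $\sigma_u$ at every site. Odd layers are defined likewise. One time step is an even layer followed by an odd one.

The same $G$ and $V$ are used at all places and times. If $G$ is symplectic, so is the dynamics.

## 2. The Result

### 2.1. Random potentials

Fix an integer $r\ge3$ and a nonzero smooth radial function $\mathsf b$ supported in the unit ball of $\mathbb R^m$. Let $\delta_k=2^{-2^k}$ and
$$u_k(q)=\delta_k^{\,r+1-m/2}\int \mathsf b\Big(\frac{q-y}{\delta_k}\Big)W_k(dy),\qquad k\ge1,$$
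where the $W_k$ are independent white noises on $\mathbb T^m$. Let $(v_k)$ be an independent copy of $(u_k)$ and put $V_k=(u_k,v_k)$. For an arbitrary fixed $V_0\in C^r$, set
$$V=V_0+\sum_{k\ge1}V_k .$$
The series converges in $C^r$, since $\mathbb E\|V_k\|_{C^r}\le C\delta_k|\log\delta_k|^{1/2}$. "Almost every $V$" refers to its law. Each $\nabla u_k(q)$ is an isotropic Gaussian vector with variance $c\delta_k^{2r}$ per coordinate, and it depends only on $W_k$ within distance $\delta_k$ of $q$.

### 2.2. Assumptions

(i) *Liouville property:* $G$ preserves $\mu$.

(ii) *Conservation law:* $G$ preserves the total energy of the cube.

(iii) *Symmetry:* $G$ commutes with the symmetries of the cube.

(iv) *Weak coupling:* $\|G-\mathrm{id}\|_{C^2}\le\epsilon$.

(v) *Nondegeneracy:* Let $K$ be the Markov operator on the spins of a cube obtained by drawing the $\theta$'s uniformly and applying $G$. There is $\gamma>0$ such that $\|Kf\|_2^2\le(1-\gamma)\|f\|_2^2$ for all mean zero $f$ on every level set $\sum E_x=e$, $0<e<2^d$.

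Let $\mu_\rho$ be the invariant product measure with one-site density proportional to $e^{\beta E}$ and mean energy $\rho\in(0,1)$. Let $\chi(\rho)$ be the variance of $E$ under it. For $x\in2\mathbb Z^d$, the *current* $J_{t,x}$ is the change of $\sum_yy_1E_y$ caused between times $t$ and $t+1$ by the collisions in $x+\{0,1\}^d$ and $x+\{1,2\}^d$. Put
$$\kappa_T(\rho)=\frac1{2^{d+1}T}\sum_{x\in2\mathbb Z^d}\ \sum_{0\le t,t'<T}\mu_\rho(J_{t,0}J_{t',x}).$$

**Theorem 2.1.** *Let $d\ge1$ and $r\ge3$. There is $m_0(d,r)$, and for each $m\ge m_0$ an $\epsilon>0$, such that the following holds for every $G$ satisfying (i)–(v), every $V_0$, and almost every $V$ with $\|V\|_{C^3}\le\epsilon$.*

*(a) As $T\to\infty$, $\kappa_T$ converges uniformly to a continuous, strictly positive function $\kappa$ on $(0,1)$.*

*(b) Run the dynamics on $(\mathbb Z/N\mathbb Z)^d$, $N$ even. Let the initial $\theta$'s be uniform and independent of the spins. Let the spins have any law with relative entropy $O(N^d)$ with respect to $\mu$, whose energy profile converges weakly in probability to $\rho_0:\mathbb T^d\to[a,1-a]$, $a>0$. Then for every $t\geq0$ and every continuous $\varphi$,*
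$$N^{-d}\sum_x\varphi(x/N)\,E_x(\lfloor tN^2\rfloor)\longrightarrow\int\varphi(x)\bar\rho(t,x)\,dx\quad\text{in probability},$$
*where $\bar\rho$ solves (1.1) with $D=\kappa/\chi$ and initial value $\rho_0$.*

Here $\bar\rho$ is the weak solution of $\partial_t\bar\rho=\Delta\Phi(\bar\rho)$, $\Phi'=D$, with values in $[a,1-a]$. Its existence and uniqueness are classical [Vz]. Local Gibbs states with profile $\rho_0$ are admissible initial laws.

**Proposition 2.2.** *For $m\ge2$ and every $\epsilon>0$ there are symplectic collisions satisfying (i)–(v).*

**Corollary 2.3.** *For $m\geq m_0$ and every such collision, (a) and (b) hold for a $C^r$-dense set of potentials with $\|V\|_{C^3}<\epsilon$.*

**Remark 2.4.** Once $V$ is chosen, only the initial condition is random. Since $V_0$ is arbitrary, the theorem is a genericity statement in the spirit of prevalence [HSY]. It says nothing about a given potential, such as $V=0$. The proof needs $r$ finite and $m$ at least a large multiple of $r$. As in [BK], time is discrete and the chaos is uniform in the energy, so autonomous Hamiltonian flows are not covered.

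Section 3 describes the RG. Section 4 compares the deterministic and noisy dynamics, Section 5 carries out the RG iteration, and Section 6 contains the nonequilibrium estimates. The main results are proved in Section 7. The Appendix treats energy shells and Proposition 2.2.

## 3. Renormalization Group for Frozen Noise

### 3.1. Notation

A *box* is a rectangle made of even cubes, with all sides at least 4. In a box $\Lambda$ we use the *closed* dynamics, which omits the collisions in cubes not contained in $\Lambda$. A *gate* is the action of one layer on one cube, or on a boundary site that takes part in no collision.

A *shell* of a finite set $Q$ is a set $\{\sum_QE_x=e\}$, $0<e<|Q|$, with its normalized Liouville measure. The projection $\Pi_Q$ averages over the shell of $Q$ with the other sites fixed. Unless stated otherwise, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ of an arbitrary shell. Inequalities valid on all shells of $Q$ will be integrated, under $\mu_\rho$ or on a shell of a larger set, without comment. Set
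$$\mathcal E(\psi)=\mathcal E_\Lambda(\psi)=\sum_{b\subset\Lambda}\|(1-\Pi_b)\psi\|^2,$$
where $b$ runs over nearest neighbor bonds. Translations are written $\tau_x$.

Constants $C,c$ may depend on $d,m,r,G$, but exponents written $C_d$ depend only on $d$. The scales of the RG are
$$\Theta_k=\delta_k^{-2r-1},\qquad T_k=\Theta_k^{20},\qquad M_k=T_k^{6n_0},$$
so that $\Theta_{k+1}=\Theta_k^2$ and $T_{k+1}=T_k^2$. The large integer $n_0(d)$ is fixed in Section 6. Then $m_0$ is chosen so that $\delta_k^{-m}\ge M_k^{C_d}$, with the exponent required in Section 4.

### 3.2. The noisy dynamics

Keep $V-V_k$, and replace every value of $\nabla u_k$ or $\nabla v_k$ used by the dynamics with an independent Gaussian vector of the same law. We call the result *system $k$*.

Between two layers, $\sigma_u$ is followed by $\sigma_v$. The two noises therefore form one isotropic Gaussian translation of $\theta$, placed between the two shears. Split it into independent halves and give one half to each adjacent gate. This changes the noise only at the first and last instants, which does not affect the law of the spins when the initial $\theta$'s are uniform. A gate now acts on densities as
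$$\mathcal G=\mathcal N\,\mathcal U\,\mathcal N,$$
where $\mathcal U$ is unitary and $\mathcal N$ is convolution in the $\theta$'s of the gate with a Gaussian of variance $c\delta_k^{2r}$.

Let $P_k$ and $P$ be the one-step operators on densities for system $k$ and for the deterministic system. When $k$ is understood, write $\Theta=\Theta_k$, $\psi_t=P_k^t\psi$, and
$$\mathcal D_T(\psi)=\|\psi\|^2-\|\psi_T\|^2 .$$
We call this the *dissipation*.

### 3.3. Fourier's law as an inequality

Let $\Lambda$ be a cubic box of side $L$ and put $X=\sum_\Lambda x_1E_x$. For a polynomial $h$ in finitely many energies, let
$$H=\sum_x(\tau_{x+\mathbf e_1}h-\tau_xh),$$
keeping the terms supported in $\Lambda$. This sum telescopes to two faces, so Lemma 8.1(b) gives, for large $L$,
$$\|H\|^2\le C_hL^{d-1}.\tag{3.1}$$
To a polynomial $\Phi_\eta(\rho)=\sum c_j\rho^j$ we associate $h=\sum c_jE_{\mathbf e_1}E_{2\mathbf e_1}\cdots E_{j\mathbf e_1}$, so that $\mu_\rho(h)=\Phi_\eta(\rho)$. We write $H^0$ for the sum built from $h^0=E_0+E_{\mathbf e_1}$.

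**Proposition 3.1.** *For almost every $V$ with $\|V\|_{C^3}\le\epsilon$ there is $C_0$ with the following property. For every $\eta>0$ there is a polynomial $\Phi_\eta$, nondecreasing on $[0,1]$, such that for all large $k$, all $T\ge T_k$, all $L\ge T^5$ and all $\psi$,*
$$|T\langle\psi,H\rangle+\langle\psi_T-\psi,X\rangle|\le\eta\,(T|\Lambda|\mathcal D_T(\psi))^{1/2},\tag{3.2}$$
$$|T\langle\psi,H^0\rangle|\le C_0\,(T|\Lambda|\mathcal D_T(\psi))^{1/2}.\tag{3.3}$$

The second term in (3.2) is the integrated current. Thus (3.2) says that the current equals $-\nabla\Phi_\eta$, up to an error that is small compared with the square root of the dissipation. The point is that $\eta$, $\Phi_\eta$ and $C_0$ do not depend on $k$, although the noise tends to zero.

### 3.4. The flow

Systems $k$ and $k+1$ both describe the deterministic dynamics up to size $M_k$. This size is much larger than the time $T_k$, which is in turn much larger than the relaxation times $\Theta_k$ and $\Theta_{k+1}$ of a gate. We deduce that $P_k^{T_k}$ and $P_{k+1}^{T_k}$ are close as bilinear forms, in *every* large volume.

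This allows us to prove a version of (3.2) at a single level $k_0$ by a soft argument, which gives no control of the length scale involved, and then to carry it to all higher levels.

## 4. Frozen Noise

### 4.1. Absence of close returns

Hyperbolicity is used only in the following lemma. Its time index counts layers.

**Lemma 4.1.** *Let $\epsilon$ be small and $\|V\|_{C^3}\le3\epsilon$. In any box or torus, fix the initial spins and let the initial $\theta$'s be uniform. Then for $(t,x)\neq(t',x')$, $y\in\mathbb T^m$ and $\delta>0$,*
$$\mathbb P(|q_{t,x}-y|\le\delta)+\mathbb P(|q_{t,x}-q_{t',x'}|\le\delta)\le C\delta^m .$$
*The same holds for $p$, and for the inverse dynamics.*

**Proof.** Lift the tori and regard the spins as points of $\mathbb R^3$. Write $z=(\theta^u,z')$, where $\theta^u$ collects the coordinates along the expanding eigenspace of $A$. Its eigenvalue $\lambda_0$ exceeds $5/2$.

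For matrices, let $\|\cdot\|$ be the larger of the $\ell^1$ and $\ell^\infty$ operator norms, and let $|\cdot|_1$ be the sum of the absolute values of the entries. Multiplying by $B$ on either side increases $|\cdot|_1$ by a factor at most $\|B\|$. The derivative of a layer has blocks
$$a_{11}=\lambda_0+O(\epsilon),\qquad a_{12},a_{21}=O(\epsilon),\qquad\|a_{22}\|\le1+O(\epsilon).$$
By locality, a variation $\dot z$ changes these blocks by at most $C\|\dot z\|_1$ in the norm $|\cdot|_1$.

Add to the initial $\theta^u$ a vector $\xi$ with independent coordinates of density $e^{-|\xi_i|}/2$. This does not change the initial law. Condition on the original point. Then
$$\partial_\xi\theta^u_t=B_{t-1}\cdots B_0,\qquad \partial_\xi z'_t=\Gamma_t\,\partial_\xi\theta_t^u,$$
where $\Gamma_0=0$ and
$$B_j=a_{11}+a_{12}\Gamma_j,\qquad\Gamma_{j+1}=(a_{21}+a_{22}\Gamma_j)B_j^{-1}.$$
By induction, $\|\Gamma_j\|\le C\epsilon$ and $\|B_j^{-1}\|\le2/5$. By Hadamard's theorem, $\xi\mapsto\theta_t^u$ is a global diffeomorphism.

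Vary $\theta^u_t$ by a unit vector of $\ell^1$. Then $\|\dot z_j\|_1\le C2^{j-t}$ for $j\le t$, and
$$|\dot\Gamma_{j+1}|_1\le\tfrac12|\dot\Gamma_j|_1+C\|\dot z_j\|_1 .$$
Hence $\sum_{j<t}|\operatorname{tr}B_j^{-1}\dot B_j|\le C$. Also $\|\dot\xi\|_1\le1$. So the logarithm of the density of $\theta_t^u$ is $C$-Lipschitz in $\ell^1$, uniformly in $t$ and in the volume.

Assume $t'\le t$, and condition also on all components of $\theta_t^u$ except $\theta^u_{t,x}\in\mathbb R^m$. The derivative of $q_{t,x}$ in this variable is $c_1I+O(\epsilon)$ with $c_1\ne0$. The derivative of $q_{t',x'}$ has norm at most $\frac25|c_1|+O(\epsilon)$. Thus $q_{t,x}$ and $q_{t,x}-q_{t',x'}$ are bi-Lipschitz functions of $\theta_{t,x}^u$. Each event occupies volume at most $C\delta^m$ in every unit cube, and the density varies by a bounded factor on such a cube.

Both eigendirections of $A$ have nonzero $q$ and $p$ components, so the other cases are identical. ∎

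### 4.2. Coarse graining

Order the $n$ sites of a box along a nearest neighbor path, and fix a shell with $e\le n/2$. For $e>n/2$, replace $E$ by $1-E$ throughout. The *heights* $(E_1+\dots+E_i)/e$, $i<n$, are uniform on a polytope. A *cell* is a cube of the grid of mesh $n^{-5n}$ that is contained in this polytope. Let $R$ be the orthogonal projection onto the span of the indicators of the cells. Its rank is at most $n^{5n^2}$.

**Lemma 4.2.** *If $\psi$ has mean zero, then $\|(1-R)\psi\|^2\le C\mathcal E(\psi)$.*

**Proof.** Averaging out the $\theta$'s and azimuths changes $\psi$ by at most $C\mathcal E(\psi)^{1/2}$ and does not increase $\mathcal E$. So let $\psi$ depend only on the heights. The projection $\Pi_i=\Pi_{\{i,i+1\}}$ then averages over the $i$-th height. On a cell, $\Pi_i\psi$ is constant in direction $i$. The Efron–Stein inequality in each cell therefore bounds the contribution of the cells to $\|(1-R)\psi\|^2$ by $\sum_i\|(1-\Pi_i)\psi\|^2$.

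It remains to bound $\psi$ outside the cells. Put
$$m_i=\min(E_i,1-E_i),\qquad l_i=\min(E_i+E_{i+1},\,2-E_i-E_{i+1}),$$
and note that $l_i\ge\max(m_i,m_{i+1})$. The event $A_i=\{\min(m_i,m_{i+1})\le n^{-4}l_i\}$ satisfies $\Pi_i1_{A_i}=2n^{-4}$.

Some $l_i$ is at least $e/2n$. Otherwise all the sums $E_i+E_{i+1}$ would be below $e/2n$, or all above $7/4$, and both cases are impossible. If no $A_i$ occurs, it follows that $m_j>n^{-4n}e/2n$ for every $j$, so the point lies in a cell. Finally,
$$\sum_i\|1_{A_i}\psi\|^2\le2\mathcal E(\psi)+4n^{-3}\|\psi\|^2\le C\mathcal E(\psi)$$
by (8.2). ∎

### 4.3. Matching

**Proposition 4.3.** *For almost every $V$ with $\|V\|_{C^3}\le\epsilon$, the following holds for all large $k$, with $M=M_k$.*

*(a) On every shell of every box with sides at most $M$, and for all $T\le M$,*
$$\|R(P^T-P_k^T)R\|\le1/M .$$

*(b) Fix in advance, for each $k$, at most $e^M$ functions of the spin trajectory up to time $M$ on tori of side at most $M$, bounded by $1$ and $e^M$-Lipschitz. For each of them and every initial spin configuration, with uniform initial $\theta$'s, the expectations in the deterministic system and in system $k$ differ by at most $1/M$.*

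We use the matrix bounded differences inequality [Tr, Corollary 7.5], applied to the Hermitian dilation. Suppose an $n'\times n'$ matrix $\mathsf m$ depends on independent variables, and changing the $i$-th variable changes $\mathsf m$ by at most $c_i$ in norm. Then
$$\mathbb P(\|\mathsf m-\mathbb E\mathsf m\|\ge s)\le2n'\exp\Big(-s^2\Big/8\sum c_i^2\Big).\tag{4.1}$$

**Proof.** Write $\delta=\delta_k$, and condition on $V-V_k$, assumed to have $C^3$ norm at most $2\epsilon$. Cutting the white noises along a grid of mesh $\delta$ writes $V_k$ as a sum of $2\delta^{-m}$ independent pieces, each supported in a ball of radius $C\delta$. Let $\widehat V_k$ be the sum of the pieces whose $C^3$ norm is at most $\delta^{1/2}$. Then $\mathbb P(\widehat V_k\ne V_k)\le e^{-c/\delta}$, and Lemma 4.1 applies to $V-V_k+\widehat V_k$.

Fix a box, a time and a shell. Up to transposition, $RP^TR$ has the matrix
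$$\mathsf m_{ab}=\mathbb P(\text{the orbit ends in cell }b\mid\text{it starts in cell }a).$$
For an event $B$, let $\mathsf m^B$ be the contribution of the orbits in $B$. All cells have the same measure. So by Schur's test, $\|\mathsf m^B\|\le\pi$ whenever $B$ has probability at most $\pi$ both given any initial cell and given any final cell. Given the final cell, the final $\theta$'s are uniform and independent of the spins, so Lemma 4.1 applies backwards in time.

*The mean.* Let $B$ be the event that $\nabla u_k$, or $\nabla v_k$, is evaluated at two points within distance $2\delta$ of each other. Until this happens, each evaluation uses a new region of white noise. So outside $B$, the law of the orbit averaged over $V_k$ coincides with its law in system $k$.

By Lemma 4.1, both conditional probabilities of $B$ are at most $CM^{2d+2}\delta^m+e^{-c/\delta}$. They are the same in the two systems, because those of $B^c$ agree. Hence $\mathbb E\mathsf m$ is within $1/4M$ of the matrix of system $k$. Replacing $V_k$ by $\widehat V_k$ changes $\mathbb E\mathsf m$ by at most $2e^{-c/\delta}$.

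*The fluctuations.* Changing one piece of $\widehat V_k$ affects only the orbits that visit its support. By Lemma 4.1 it changes $\mathsf m$ by at most $CM^{d+1}\delta^m$. By (4.1), a deviation of size $1/4M$ has probability at most
$$2n^{5n^2}\exp(-cM^{-2d-4}\delta^{-m}).$$
By the choice of $m_0$, we can sum this over all boxes and times and over $\exp(M^{C_d})$ values of $e$, and then apply the Borel–Cantelli lemma.

*All shells.* Take these values to be the positive multiples of $\exp(-M^{C_d})$. Round $e$ down to such a value $e'$, or up to the first one if there is none below. Every cell for $e$ is a cell for $e'$.

Start two orbits with energies $e$ and $e'$ from the same heights, azimuths and $\theta$'s, and with the same noise. Their final heights differ by at most $C^Tn^C|e-e'|^{1/2}$. For $e\ge1/4$ this holds because a spin is a $\frac12$-Hölder function of its energy. For smaller $e$, use the coordinates $(E/e)^{1/2}e^{i\alpha}$, where $\alpha$ is the azimuth. The collision fixes the spin configuration of zero energy and is $C^2$. In these coordinates it is therefore uniformly Lipschitz in all variables and in $\sqrt e$.

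Since the shell measure is invariant, an entry of $\mathsf m$ changes by at most the relative volume of the corresponding neighborhood of the boundary of a cell. This is negligible even after multiplication by the rank of $R$. This proves (a).

For (b), repeat the argument for the mean and the fluctuations with a $1\times1$ matrix and fixed initial spins. Both expectations are $\exp(M^{C_d})$-Lipschitz in the initial spins, so a net of $\exp(M^{C_d})$ configurations suffices. ∎

From now on $V$ is fixed and satisfies Proposition 4.3, and all levels $k$ are large.

## 5. The Linear Analysis

### 5.1. Dissipation

For a gate $g$ on a cube, let $\Pi_g$ be the shell average of the cube. For a one-site gate, let it be the average over $\theta$. In both cases $\mathcal G\Pi_g=\Pi_g\mathcal G=\Pi_g$.

**Lemma 5.1.** *Let $\mathcal T$ be a product of gates of system $k$. Let $\psi_g$ be the state just before the gate $g$, and put $\mathcal D(\psi)=\|\psi\|^2-\|\mathcal T\psi\|^2$. Then*
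$$\sum_g\|(1-\Pi_g)\psi_g\|^2\le\Theta\mathcal D(\psi),\qquad|\langle\phi,(\mathcal T-1)\psi\rangle|^2\le4\Theta\mathcal D(\psi)\sum_g\|(1-\Pi_g)\phi\|^2.\tag{5.1}$$
*If the cubes among the first $n$ gates form a connected family with union $Q$, then*
$$\|(1-\Pi_Q)\psi\|^2\le Cn^{C_d}\Theta\mathcal D(\psi).\tag{5.2}$$
*In a box, for $P_k$ and likewise for $P_k^*$,*
$$\mathcal D_T(\psi)+\|\psi_T-\psi\|^2\le C\Theta T\mathcal E(\psi),\tag{5.3}$$
$$\|\psi_T-\psi\|^2\le C\Theta T\mathcal D_T(\psi),\tag{5.4}$$
$$\sum_{t=1}^T\mathcal E(\psi_t)\le C\Theta\mathcal D_T(\psi).\tag{5.5}$$

**Proof.** Let $\Pi^\theta$ average over the $\theta$'s of a gate. The two factors $\mathcal N$, together with the bound $\|\mathcal N\psi-\Pi^\theta\psi\|\le\|(1-\Pi^\theta)\psi\|$, give
$$\|\psi\|^2-\|\mathcal G\psi\|^2\ge c\delta_k^{2r}\big(\|(1-\Pi^\theta)\psi\|^2+\|(1-\Pi^\theta)\mathcal U\Pi^\theta\psi\|^2\big).$$
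The on-site maps preserve Lebesgue measure, so $\Pi^\theta\mathcal U\Pi^\theta=K^*\Pi^\theta$ for a cube. By (v), the right side is at least $\Theta^{-1}\|(1-\Pi_g)\psi\|^2$. Summing over gates gives the first bound in (5.1). The second follows from $\mathcal G-1=(1-\Pi_g)(\mathcal G-1)(1-\Pi_g)$.

For the first $n$ gates, (5.1) gives $\|\psi-\psi_g\|\le2(n\Theta\mathcal D)^{1/2}$, and hence $\|(1-\Pi_g)\psi\|\le3(n\Theta\mathcal D)^{1/2}$. Any two sites of $Q$ can be brought into one cube by $O(n)$ swaps inside cubes. So (8.1) gives (5.2).

The left side of (5.3) equals $2\langle\psi,\psi-\psi_T\rangle$. By (5.1) this is at most $C(\Theta T\mathcal E(\psi)\mathcal D_T(\psi))^{1/2}$, which proves (5.3).

A single layer is the identity on the range of $\prod_g\Pi_g$, and its squared norm on the orthogonal complement is at most $1-\Theta^{-1}$. This gives (5.4) for one layer, and Cauchy–Schwarz gives the general case.

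It suffices to prove (5.5) for $T=1$. For each bond $b$, choose a bounded connected family of gates, whose union $Q_b$ contains $b$, that can be applied last within the time step. For $P_k$, take the even gates of a box of side 4 containing $b$, and the odd gates meeting this box. For $P_k^*$, take the even gates of this box and its central odd gate.

Split the bonds into boundedly many classes with disjoint $Q_b$. For a given class, apply its families last, one after another. Later gates commute with $\Pi_{Q_b}$. So (5.2) bounds $\|(1-\Pi_b)\psi_1\|^2$ by $C\Theta$ times the dissipation of the family of $b$. Now sum over $b$. ∎

Call a bounded function $W$ *centered* if it depends only on a box $Q$ and $\Pi_QW=0$. Let $Z$ be a sum of $n$ centered functions with bounded diameters, sup norms and overlaps. By (8.2),
$$|\langle\psi,Z\rangle|\le C(n\mathcal E(\psi))^{1/2},\tag{5.6}$$
with $C$ depending on those bounds.

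### 5.2. Consecutive scales

**Proposition 5.2.** *In every cubic box of side at least $T_k^3$,*
$$|\langle\phi,(P_{k+1}^{T_k}-P_k^{T_k})\psi\rangle|\le C\Theta_{k+1}\big(T_k\,\mathcal E(\phi)\,\mathcal E(\psi)\big)^{1/2}.$$

**Proof.** Put $T=T_k$, $\ell=T^2$ and $\Theta=\Theta_{k+1}$.

First consider a box with sides in $[\ell,3\ell]$, and let $\Delta=P_{k+1}^T-P_k^T$. Both $\Delta$ and $\Delta^*$ kill constants, so we may take $\phi$ and $\psi$ of mean zero. Write
$$\langle\phi,\Delta\psi\rangle=\langle\Delta^*\phi,(1-R)\psi\rangle+\langle(1-R)\phi,\Delta R\psi\rangle+\langle\phi,R\Delta R\psi\rangle .$$
Lemma 4.2 and (5.3) bound the first two terms by $C(\Theta T\mathcal E(\phi)\mathcal E(\psi))^{1/2}$. Proposition 4.3(a) at levels $k$ and $k+1$ gives $\|R\Delta R\|\le2/M_k\le\ell^{-2}$. By (8.2), the third term obeys the same bound.

Now cut the large box into boxes $\Lambda_i$ with sides in $[\ell,3\ell]$. Averaging over the position of the cuts, we can arrange that the bonds within distance $CT$ of a cut contribute at most $C(T/\ell)\mathcal E(\phi)$ to $\mathcal E(\phi)$.

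In either system, the closed dynamics in $\Lambda$ and the product of the closed dynamics in the $\Lambda_i$ share all gates whose backward light cones avoid the cuts. These gates can be applied first, and the remaining gates lie within distance $CT$ of the cuts. By (5.1) and (5.3), the two matrix elements between $\phi$ and $\psi$ differ by at most
$$C\big(\Theta T(T/\ell)\mathcal E(\phi)\big)^{1/2}\big(\Theta T\mathcal E(\psi)\big)^{1/2}=C\Theta\big(T\mathcal E(\phi)\mathcal E(\psi)\big)^{1/2}.$$

Finally, change system $k$ to system $k+1$ in one $\Lambda_i$ at a time. The operators on the other boxes are contractions commuting with $\Pi_b$ for $b\subset\Lambda_i$. So the first part of the proof applies to each term, and Cauchy–Schwarz in $i$ concludes. ∎

### 5.3. The first scale

In this subsection the level $k_0$ is fixed. Sums of translates run over $x\in2\mathbb Z^d$. Put
$$\nabla h=\sum_{y\in\{0,1\}^d}(\tau_{y+\mathbf e_1}h-\tau_yh),$$
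and write $\nabla E$ for $\nabla E_0$.

**Proposition 5.3.** *For every $\eta'>0$ there are a polynomial $\Phi_\eta$, nondecreasing on $[0,1]$, and a constant $L_*$ with the following property. On each shell of each cubic box of side at least $L_*$, there is a function $Y$ such that*
$$\mathcal E(Y)\le\Theta_{k_0}^3|\Lambda|,\qquad\|Y-X\|^2\le L_*|\Lambda|,$$
$$|\langle\psi,(P_{k_0}^*-1)Y+H\rangle|\le\eta'(|\Lambda|\mathcal E(\psi))^{1/2}\quad\text{for all }\psi.\tag{5.7}$$

For centered $W$ and $\rho\in[0,1]$, define
$$\|W\|_\rho=\limsup_{L\to\infty,\ e/|\Lambda|\to\rho}\ \sup_\psi\frac{|\langle\psi,\sum_x\tau_xW\rangle|}{(|\Lambda|\mathcal E(\psi))^{1/2}},$$
keeping the translates whose box lies in $\Lambda$. By (5.6), boundary terms do not matter. This is a seminorm, and it is upper semicontinuous in $\rho$.

For $0<\rho<1$, consider the formal sums
$$\Psi=\sum_y(\xi\cdot y)E_y+\sum_x\tau_xf,$$
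with $\xi\in\mathbb R^d$ and $f\in L^2(\mu_\rho)$ local. Let $\mathsf e(\Psi)$ be their energy $\mathcal E$ per even cube under $\mu_\rho$. The covariance $[W,\Psi]$ under $\mu_\rho$ is a finite sum. Let
$$\|W\|_*=\sup_\Psi\,[W,\Psi]/\mathsf e(\Psi)^{1/2}.$$

**Lemma 5.4.** *For $0<\rho<1$, $\|W\|_\rho\le C(\rho)\|W\|_*$.*

This replaces Varadhan's theorem on closed forms. The averaged conditional expectation in the proof comes from [Va]; see also [GGM, FGW].

**Proof.** Put
$$Q_j=[-2j,2j+1]^d,\qquad\omega_\ell(x)=\ell^{-1}\#\{j\in[\ell,2\ell):x\in Q_j\},\qquad W_\ell=\sum_x\omega_\ell(x)\tau_xW.$$
We work in $L^2(\mu_\rho)$, and $\mathsf E_Q$ denotes conditional expectation given the sites of $Q$. Let $\psi$ depend on $Q_{3\ell}$ and satisfy $\Pi_{Q_{3\ell}}\psi=0$. Write $\mathcal E=\mathcal E_{Q_{3\ell}}(\psi)$, so that $\|\psi\|^2\le C\ell^2\mathcal E$. Set
$$f=\ell^{-1}\sum_{\ell\le j<2\ell}\mathsf E_{Q_j}\psi .$$

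A bond $b$ crosses the boundary of at most one $Q_j$. If $y$ is its outer endpoint, then
$$\|(1-\Pi_b)f\|\le\|(1-\Pi_b)\psi\|+\ell^{-1}\|(\mathsf E_{Q_j\cup y}-\mathsf E_{Q_j})\psi\|.$$
For other bonds the last term is absent. These increments are mutually orthogonal, so $\mathcal E(f)\le C\mathcal E$. Hence $\Psi=\sum\tau_xf$ satisfies $\mathsf e(\Psi)\le C\ell^d\mathcal E$. Moreover,
$$[W,\Psi]=\langle\psi,W_\ell\rangle+\ell^{-1}\langle\psi,Z\rangle,\qquad Z=\sum_{j,x}\big(\mathsf E_{Q_j}\tau_xW-1_{x\in Q_j}\tau_xW\big).$$

Only $x$ near $\partial Q_j$ contribute to $Z$. The terms near edges have total $L^2$ norm $O(\ell^{(d-1)/2})$. The other terms form, for each of the $2d$ faces, a sum over a truncated pyramid of translates of one bounded local function $f'$ of mean zero. For a face normal to $\mathbf e_i$, summing in that direction gives
$$\operatorname{Cov}\Big(f',\sum_yE_y\Big)=\pm\Big[W,\sum_y\lfloor y_i/2\rfloor E_y\Big].$$
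This is at most $C(\rho)\|W\|_*$ in absolute value. Subtract from $f'$ the multiple of $E_0-\rho$ that cancels this covariance. The subtracted terms have total norm at most $C(\rho)\|W\|_*\ell^{d/2}$.

Now tile the pyramid by boxes of side $\ell'$. In each box, the sum of the translates of $f'$ is a centered function plus its shell average. By Lemma 8.1(c), this average has norm $O(1)$. The translates not contained in a box form a fraction $O(1/\ell'+\ell'/\ell)$ of all of them. Using (5.6), we get
$$|\langle\psi,Z\rangle|\le\ell^{d/2}\Big(C(\rho)\|W\|_*+O\big((1/\ell'+\ell'/\ell)^{1/2}\big)\Big)\|\psi\|+C_{\ell'}(\ell^d\mathcal E)^{1/2}.$$
Letting $\ell\to\infty$ and then $\ell'\to\infty$ gives
$$|\langle\psi,W_\ell\rangle|\le(C(\rho)\|W\|_*+o(1))(\ell^d\mathcal E)^{1/2}.$$

Let $\alpha_\ell(e)$ be the best constant in this inequality on the shell $e$ of $Q_{3\ell}$. It is bounded in $e$. The best constant under $\mu_\rho$ is $\mu_\rho(\alpha_\ell^2)^{1/2}$, which is continuous in $\rho$. In a large box, $\sum\tau_xW$ equals the sum of the translates of $W_\ell/\sum_x\omega_\ell(x)$, up to boundary terms. Cauchy–Schwarz and Lemma 8.1(b) therefore give $\|W\|_\rho\le C\mu_\rho(\alpha_\ell^2)^{1/2}$ for every $\ell$. ∎

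**Proof of Proposition 5.3.** Let $w_n$ be the conditional expectation of $n^{-1}\sum_{t<n}J_{t,0}$ given the initial state, in system $k_0$ on $\mathbb Z^d$. It is centered, because shell measures are stationary. In a box, $\sum_x\tau_xw_n$ equals $n^{-1}(P_{k_0}^{*n}-1)X$ up to $O(L^{d-1})$ centered boundary terms.

Fix $0<\rho<1$. Apply (5.1) and (5.3) in large boxes and divide by the volume. This gives
$$\|w_n\|_*\le C\Theta,\qquad\Big|\Big[w_n,\sum_x\tau_xf\Big]\Big|\le C_f(\Theta/n)^{1/2}.$$
By reflection symmetry, $[w_n,\sum y_iE_y]=0$ for $i\neq1$. For $i=1$ this covariance is nonpositive, since $P_{k_0}$ is a contraction. On the other hand,
$$[\nabla h,\Psi]=2^d\chi(\rho)\,\xi_1\frac{d}{d\rho}\mu_\rho(h).\tag{5.8}$$
So a subsequence of $w_n$ converges weakly, in the Hilbert space dual to $\mathsf e$, to $-D_\rho\nabla E$ for some $D_\rho\ge0$. By Mazur's lemma and Lemma 5.4, some $w$ in the convex hull $\mathcal K$ of the $w_n$ makes $\|w+D_\rho\nabla E\|_\rho$ as small as we like.

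At $\rho=0$ and $\rho=1$, the seminorms of $w_n$ and $\nabla h$ vanish. Indeed, they are bounded by a constant times the $L^2$ norm of the function, which tends to zero at these densities by Lemma 8.1(b).

Upper semicontinuity and a partition of unity now give a continuous $\widetilde D\ge0$ on $[0,1]$ and elements $w(\rho)\in\mathcal K$ for which $\|w(\rho)+\widetilde D(\rho)\nabla E\|_\rho$ is uniformly small. Choose a polynomial with $\Phi_\eta'\ge0$ uniformly close to $\widetilde D$. By (5.8) and Lemma 5.4,
$$\|\nabla h-\Phi_\eta'(\rho)\nabla E\|_\rho=0 .$$
We may thus arrange that $\|w(\rho)+\nabla h\|_\rho<\eta'/2$ for all $\rho$. By compactness, finitely many elements of $\mathcal K$ serve for all shells of all large boxes.

If $w=\sum c_nw_n$ is the element chosen for a shell, put
$$Y=\sum_n\frac{c_n}n\sum_{t<n}P_{k_0}^{*t}X .$$
Then $(P_{k_0}^*-1)Y$ equals $\sum\tau_xw$ up to boundary terms, which proves (5.7). By (5.5) and (5.3), $\mathcal E(Y)\le C\Theta^2\mathcal E(X)\le\Theta^3|\Lambda|$. The bound on $Y-X$ follows from (5.3). ∎

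### 5.4. Proof of Proposition 3.1

Take $h$ and $Y$ from Proposition 5.3 with $\eta'=\Theta_{k_0}^{-2}$, and enlarge $L_*$ so that $L_*\ge C_h$ in (3.1). We keep the same $h$ and $Y$ at all levels. For $k\ge k_0$, let $a_k$ be the best constant in
$$|T\langle\psi,H\rangle+\langle\psi_T-\psi,Y\rangle|\le a_k(T|\Lambda|\mathcal D_T(\psi))^{1/2},\qquad T\ge T_k,\quad L\ge L_*T^4.\tag{5.9}$$

We may trim the time interval. Let $0\le t'<t''\le T$ with $T'=t''-t'\ge T-2\sqrt T$, and let $\bar\psi$ be any convex combination of $\psi_0,\dots,\psi_T$. Then the left side of (5.9) is at most
$$\frac T{T'}\big|T'\langle\bar\psi,H\rangle+\langle\psi_{t''}-\psi_{t'},Y\rangle\big|+C\Theta_k^{-3}(T|\Lambda|\mathcal D_T(\psi))^{1/2}.\tag{5.10}$$
Indeed, by (5.4) and (3.1), replacing $\psi$ by $\bar\psi$ contributes $CT(\Theta C_h/L)^{1/2}$ to the constant. By (5.1), the two ends and the factor $T/T'$ contribute at most $C\Theta^2T^{-1/4}$.

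At level $k_0$, sum (5.7) over $\psi_1,\dots,\psi_{T-1}$ and use (5.5) and (5.10). This gives $a_{k_0}\le\Theta_{k_0}^{-1}$.

For the inductive step, let $\psi_t$ evolve in system $k+1$. Put $\Theta=\Theta_{k+1}$ and $S=T_k=\Theta^{10}$, and let $T\ge S^2$. By (5.5), we can choose $1\le t_0\le S$ such that the times $t_i=t_0+iS\le T$, $0\le i\le I$, satisfy
$$\sum_i\mathcal E(\psi_{t_i})\le C\Theta\mathcal D_T(\psi)/S.\tag{5.11}$$
Let $\phi_i=P_k^S\psi_{t_i}$ for $i<I$. Proposition 5.2 and (5.11) give
$$\sum_i|\langle\psi_{t_{i+1}}-\phi_i,Y\rangle|\le C\Theta^3S^{-1/2}(T|\Lambda|\mathcal D_T(\psi))^{1/2}.$$
Since $\|\psi_{t_{i+1}}\|^2-\|\phi_i\|^2\le2\langle\psi_{t_{i+1}},\psi_{t_{i+1}}-\phi_i\rangle$, they also give
$$\sum_i\big(\|\psi_{t_i}\|^2-\|\phi_i\|^2\big)\le(1+C\Theta^2S^{-1/2})\,\mathcal D_T(\psi).$$
Apply (5.9) at level $k$, with time $S$, to each $\psi_{t_i}$, $i<I$. Sum, and use the last two bounds and (5.10). The result is the RG recursion
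$$a_{k+1}\le(1+\Theta_{k+1}^{-1})a_k+\Theta_{k+1}^{-1}.\tag{5.12}$$
Hence $a_k\le4/\Theta_{k_0}$ for all $k\ge k_0$.

It remains to replace $Y$ by $X$. By (5.5), some $1\le t\le\sqrt T$ has $\mathcal E(\psi_t)\le C\Theta_k\mathcal D_T(\psi)/\sqrt T$. Using (5.4) up to time $t$ and (5.3) afterwards, we get
$$\|\psi_T-\psi\|\le C\Theta_kT^{1/4}\mathcal D_T(\psi)^{1/2}.$$
So the replacement adds at most $CL_*^{1/2}\Theta_kT^{-1/4}$ to the constant, and this tends to zero as $k\to\infty$. Choosing $k_0$ with $5/\Theta_{k_0}\le\eta$ proves (3.2).

For (3.3), run the same iteration with $Y=0$ and $H=H^0$, starting from one fixed level. The initial constant is finite by (5.6), (5.5) and (5.10). ∎

## 6. The Nonlinear Analysis

Given $N$, let $k$ be the largest level with $T_k^{n_0}\le N$. Then $N^3\le M_k$. In this section we work in system $k$, and set $T=T_k$ and $L=T^{d+6}$. We take $n_0$ so large that all the factors $L^{C_d}$ below are at most $N^{1/4}$.

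### 6.1. Blocks

The *block* $B$ has base $Q_{4L}$. It consists of the gates of the first $T+1$ time steps whose backward light cones lie in the base. Let $\mathcal T_B$ be their product and $\mathcal D_B$ its dissipation.

For a function $S$ of the trajectory in $B$, let $\bar S$ be its conditional expectation given the initial state. Call $S$ *centered* if $\bar S$ has mean zero on every shell of the base. In that case, let $\alpha(S)$ be the best constant in
$$|\langle\psi,\bar S\rangle|\le\alpha(S)\,\mathcal D_B(\psi)^{1/2}.$$
By (5.2), applied to the first time step,
$$\|(1-\Pi_{Q_{4L}})\psi\|^2\le L^{C_d}\mathcal D_B(\psi),\qquad\alpha(S)\le L^{C_d}\|S\|_\infty.\tag{6.1}$$

With $\omega=\omega_L$ as in Lemma 5.4, and with the gradients evaluated at time 0, define
$$S^\eta=\sum_x\omega(x)\Big(T\tau_x\nabla h+\sum_{t=1}^TJ_{t,x}\Big),\qquad S^0=T\sum_x\omega(x)\tau_x\nabla h^0 .$$

**Proposition 6.1.** *For large $N$, $\alpha(S^\eta)\le C\eta(TL^d)^{1/2}$ and $\alpha(S^0)\le CC_0(TL^d)^{1/2}$.*

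**Proof.** Let $\psi'$ be the state after the first time step of $B$. As in (5.4) and (5.5),
$$\|\psi'-\psi\|^2+\mathcal E_{Q_{3L}}(\psi')\le C\Theta\mathcal D_B(\psi).$$
For $L\le j<2L$, let $\mathcal D^j$ be the dissipation of $\psi'$ during $T$ steps of the closed dynamics in $Q_j$.

The gates whose backward light cones avoid $\partial Q_j$ are shared with $B$ and can be applied first. They dissipate at most $\mathcal D_B(\psi)$. For any other gate $g$, let $Q^g\subset Q_j$ be a box of side at most $CT$ containing its backward cone. Earlier gates outside this cone commute with $\Pi_g$, and gates inside it commute with $\Pi_{Q^g}$. So $g$ dissipates at most
$$\|(1-\Pi_{Q^g})\psi'\|^2\le CT^2\mathcal E_{Q^g}(\psi').$$
A given bond is counted for at most $CT$ values of $j$, and for at most $CT^{d+1}$ gates each time. Therefore
$$L^{-1}\sum_j\mathcal D^j\le(1+C\Theta T^{d+4}/L)\,\mathcal D_B(\psi)\le2\mathcal D_B(\psi).$$

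Apply (3.2) to $\psi'$ in each $Q_j$, and average over $j$. The average of the expressions inside the absolute value differs from $\langle\psi,\overline{S^\eta}\rangle$ in three ways:

- by the currents of $O(T^2L^{d-1})$ gates near $\partial Q_j$, which we bound using (5.1);
- by $T$ times $O(L^{d-1})$ gradient terms near $\partial Q_j$, which we bound using (5.6);
- by evaluating the gradients at time 1 instead of time 0, which we bound as in (3.1).

Each difference is at most $C_h(\Theta T/L)^{1/2}(TL^d\mathcal D_B(\psi))^{1/2}$, and the prefactor tends to zero. The bound for $S^0$ follows from (3.3) in the same way. ∎

### 6.2. The entropy bound

We use the entropy inequality and the Feynman–Kac formula as in [GPV, KL]. Consider finitely many sums
$$\Sigma^i=N^{-d}\sum_{t\le CN^2}\ \sum_{y}\lambda^i_{t,y}S^i_{t,y},$$
where $y$ runs over the points of $2\mathbb Z^d$ in the torus. Here $S^i_{t,y}$ is a centered function on the block translated by $(t,y)$, and
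$$\|S^i_{t,y}\|_\infty\le L^{C_d},\qquad|\lambda^i_{t,y}|\le\bar\lambda^i_{t,y}\le L^{C_d}/N,$$
with $\bar\lambda^i_{t,y}$ deterministic. The coefficient $\lambda^i_{t,y}$ may depend on the state at time $t$ in a fixed translate of the base that is disjoint from the base. Bases larger by a fixed factor are also allowed.

**Lemma 6.2.** *For initial laws as in Theorem 2.1 and $0<\beta\le N^{1/2}$,*
$$\mathbb E\max_i\Big(\Sigma^i-C\beta TL^dN^{-d}\sum_{t,y}\big(\bar\lambda^i_{t,y}\alpha(S^i_{t,y})\big)^2\Big)\le\frac C\beta+o(1).$$

**Proof.** Split the pairs $(t,y)$ into $n\le CTL^d$ classes. Within a class, the times are congruent modulo $T+1$. At equal times the bases are disjoint from each other and from the boxes on which the coefficients depend. In each class the terms $\lambda(S-\bar S)$ are martingale differences. Their total contribution to $\Sigma^i$ has $L^2$ norm at most $L^{C_d}N^{-d/2}$, so we may replace $S$ by $\bar S$.

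On one shell of a base, let $|\lambda|\le L^{C_d}N^{-1/2}$. Put $\psi'=e^{\lambda\bar S}\psi$, let $c'$ be its mean, and let $\mathcal D=\mathcal D_B(\psi')$. By (6.1),
$$\|\psi'\|^2-\|\psi\|^2\le2\lambda\langle\bar S,\psi'^2\rangle\le4|\lambda c'|\,\alpha(S)\mathcal D^{1/2}+L^{C_d}|\lambda|\mathcal D\le8\lambda^2\alpha(S)^2c'^2+\mathcal D .$$
Hence $\|\mathcal T_Be^{\lambda\bar S}\|\le\exp(C\lambda^2\alpha(S)^2)$.

For one class, the exponential moment of $\sum\lambda\bar S$ in equilibrium is a matrix element of a product of such operators and of contractions. Hölder's inequality over the classes gives
$$\log\mathbb E_\mu\exp\Big(\beta\sum\lambda\bar S\Big)\le Cn\beta^2\sum(\bar\lambda\alpha)^2 .$$
Bound the exponential of the maximum by the sum of the exponentials, and apply the entropy inequality. ∎

Take $\beta=N^{1/2}$ and use (6.1). We find that any such sum with coefficients at most $L^{C_d}N^{-2}$ tends to zero in $L^1$. We call these sums *negligible*.

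### 6.3. Closing the equation

Let $\bar E_y$ be the average energy near $y$ in which the even cube at $x$ has weight proportional to $\omega(x-y)$. For smooth $\varphi$ and macroscopic times $t'<t''$, put
$$\mathcal R_N(\varphi)=N^{-d}\sum_{t'N^2\le t<t''N^2}\Big[\sum_x\varphi\,\big(E_x(t+1)-E_x(t)\big)-\frac{2^d}{N^2}\sum_y\Delta\varphi\;\Phi_\eta(\bar E_y(t))\Big].$$
The test functions are evaluated at the corresponding macroscopic points.

**Proposition 6.3.** *(a) For every $\beta>0$ and finitely many $\varphi_i$,*
$$\limsup_N\mathbb E\max_i\Big(\mathcal R_N(\varphi_i)-C\beta\eta^2\int_{t'}^{t''}\!\!\int|\nabla\varphi_i|^2\Big)\le C/\beta .$$

*(b) For every $t_*>0$, uniformly in $z\in2\mathbb Z^d$,*
$$N^{-d-2}\sum_{t<t_*N^2}\sum_y\mathbb E(\bar E_y(t)-\bar E_{y+z}(t))^2\le C|z|/N+o(1).$$

*The constants do not depend on $\eta$.*

**Proof.** (a) Expand $\varphi$ in each gate. The first term of $\mathcal R_N$ becomes $N^{-d-1}\sum\partial_1\varphi\,J_{t,x}$, plus the corresponding terms for the other directions, plus a negligible sum. By symmetry it suffices to treat direction 1. Let
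$$\lambda_{t,y}=\frac{\partial_1\varphi(t/N^2,y/N)}{NT\sum_x\omega(x)} .$$
In $\sum\lambda_{t,y}S^\eta_{t,y}$, the coefficients of $J_{t,x}$ and $\tau_x\nabla h$ are $N^{-1}\partial_1\varphi+O(LN^{-2})$. The errors form negligible sums. The exception is within $T$ steps of the ends of the time interval, and those steps contribute $O(T/N)$.

Summation by parts turns the gradient term into $-N^{-2}\sum\partial_1^2\varphi\,\tau_xh$, summed over all sites. Shell measures are exchangeable. So the weighted average of $\tau_xh$ near $y$ differs from $\Phi_\eta(\bar E_y)$ by a centered function plus $O(L^{-d})$, and this difference is again negligible. Proposition 6.1 and Lemma 6.2 now give (a).

(b) Let
$$\mathcal C(z)=N^{-d-2}\sum_{t,y}\mathbb E\,\bar E_y(t)\bar E_{y+z}(t).$$
The left side of (b) equals $2\mathcal C(0)-2\mathcal C(z)$.

For $|z|_\infty\le30L$, exchangeability shows that $\bar E_y(\bar E_{y+z}-\bar E_y)$ is centered up to $O(L^{-d})$. Hence $\mathcal C(z)-\mathcal C(0)=o(1)$.

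For $|z|_\infty\ge20L$, note that
$$S^0_{t,y+z}=2^dT\Big(\sum_x\omega(x)\Big)(\bar E_{y+z+2\mathbf e_1}-\bar E_{y+z}).$$
Apply Lemma 6.2 with $\beta=1$ and coefficients $\pm\bar E_y/(NTL^d)$. It gives $|\mathcal C(z+2\mathbf e_1)-\mathcal C(z)|\le C/N$, and likewise in the other directions. Summing along a path to $z$ proves (b). ∎

## 7. Proof of the Main Results

**Proof of Theorem 2.1(a).** For $T_k\le T<T_{k+1}$, let $\kappa_T^{(k)}$ be defined as $\kappa_T$, but in system $k$. Both quantities are expectations of the same function of the spin trajectory on a torus of side $CT$. This function is bounded by $CT^{d+2}$. Proposition 4.3(b) therefore gives $\kappa_T-\kappa_T^{(k)}\to0$, uniformly in $\rho$.

Apply (3.2) and (3.3) under $\mu_\rho$ with $\psi=X$, and let $L\to\infty$. By stationarity, $2\langle X,(1-P_k^T)X\rangle$ is the mean square of the integrated current. Thus
$$\frac{\langle X,(1-P_k^T)X\rangle}{T|\Lambda|}\to\kappa_T^{(k)},\qquad\frac{\langle X,H\rangle}{|\Lambda|}\to\chi\Phi_\eta',$$
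while $\mathcal D_T(X)\le2\langle X,(1-P_k^T)X\rangle$. We obtain, for all large $T$,
$$|\chi\Phi_\eta'-\kappa_T^{(k)}|\le\eta\,(2\kappa_T^{(k)})^{1/2},\qquad2\chi\le C_0(2\kappa_T^{(k)})^{1/2}.$$

The first bound with $\eta=1$ shows that $\kappa_T^{(k)}$ is bounded. For general $\eta$, it then gives $\sup_\rho|\chi\Phi_\eta'-\kappa_T|\le C\eta$ for large $T$. So $\kappa_T$ converges uniformly to a continuous $\kappa$. The second bound gives $\kappa\ge2\chi^2/C_0^2>0$.

Normalize $\Phi$ and $\Phi_\eta$ to vanish at $1/2$. Then $\Phi_\eta\to\Phi$ uniformly on $[a,1-a]$ as $\eta\to0$. ∎

**Proof of Theorem 2.1(b).** We first treat system $k(N)$. Let $\pi^N(s,x)=E_{\lfloor Nx\rfloor}(\lfloor sN^2\rfloor)$. Since $0\le\pi^N\le1$, the pair consisting of $\pi^N$ on $[0,t]\times\mathbb T^d$ and $\pi^N(t,\cdot)$ is tight in the weak-* topology. Let $(\rho,\rho_t)$ be a limit in law.

Use Proposition 6.3(a) with $\eta=1$, $\beta=|t''-t'|^{-1/2}$ and a time-independent smooth $\varphi$. It gives
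$$\limsup_N\mathbb E\Big|\int\varphi\,(\pi^N(t'')-\pi^N(t'))\Big|\le C_\varphi|t''-t'|^{1/2}.$$
Together with Proposition 6.3(b), this allows us to replace $\bar E_y(t)$ in $\mathcal R_N$ by a space-time mollification of $\pi^N$. The $L^1$ error vanishes as $N\to\infty$ and the mollification is then removed. The mollified expression is weak-* continuous.

Now take $\beta=1/\eta$ in Proposition 6.3(a), and let the $\varphi_i$ exhaust a dense sequence. The functional
$$\mathcal R(\varphi)=\int\varphi(t)\rho_t-\int\varphi(0)\rho_0-\iint\big(\rho\,\partial_s\varphi+\Phi_\eta(\rho)\Delta\varphi\big)$$
then satisfies
$$\mathbb E\sup_\varphi\Big(\mathcal R(\varphi)-C\eta\iint|\nabla\varphi|^2\Big)\le C\eta .$$
By the Riesz representation theorem,
$$\partial_s\rho=\Delta\Phi_\eta(\rho)-\nabla\cdot\mathbf f_\eta,\qquad\mathbb E\iint|\mathbf f_\eta|^2\le C\eta^2,$$
with initial value $\rho_0$ and final value $\rho_t$.

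The difference $\rho-\bar\rho$ has mean zero and is bounded by 1. Test its equation against $(-\Delta)^{-1}(\rho-\bar\rho)$. Since $\Phi_\eta$ is nondecreasing,
$$\tfrac12\,\mathbb E\|\rho_t-\bar\rho(t)\|_{H^{-1}}^2\le t\sup_{[a,1-a]}|\Phi_\eta-\Phi|+C\sqrt t\,\eta .$$
The left side does not depend on $\eta$, so it vanishes. This proves (b) for system $k(N)$.

To return to the deterministic system, fix a dense sequence $(\varphi_i)$ in $C(\mathbb T^d)$ with $\|\varphi_i\|_\infty\le i$. Apply Proposition 4.3(b) to the functions
$$\min\Big(1,\Big|N^{-d}\sum_x\varphi_i(x/N)E_x(t')-c'\Big|\Big),\qquad i,N,t',|c'|\le M_k,\quad c'\in M_k^{-1}\mathbb Z .$$
Since $N^3\le M_{k(N)}$, these cover the times we need. Their expectations in the two systems differ by at most $1/M_k$, uniformly in the initial spins. The convergence therefore holds for the deterministic system and every admissible initial law. ∎

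**Proof of Corollary 2.3.** The centered Gaussian series $\sum_{k\ge1}V_k$ gives positive probability to every $C^r$ neighborhood of zero, and $V_0$ is arbitrary. ∎

## 8. Appendix: Energy Shells

### 8.1. Shell measures

**Lemma 8.1.** *(a) For a set $Q$ of $n\ge2$ sites,*
$$\|(1-\Pi_Q)\psi\|^2\le\frac Cn\sum_{\{x,y\}\subset Q}\|(1-\Pi_{\{x,y\}})\psi\|^2.\tag{8.1}$$
*For a rectangle with sides at most $\ell$,*
$$\|(1-\Pi_Q)\psi\|^2\le C\ell^2\mathcal E_Q(\psi).\tag{8.2}$$

*(b) The marginal of the shell measure of energy $\rho n$ on at most $n/2$ sites is bounded by $C\mu_\rho$, uniformly in $\rho$.*

*(c) Let $f$ be bounded and local, with mean zero under $\mu_\rho$ and uncorrelated with the total energy. If $Q$ has $n$ sites and contains the support of $f$, then $\|\Pi_Qf\|_{L^2(\mu_\rho)}=O(1/n)$.*

**Proof.** (a) The $\theta$'s and azimuths are handled by the Efron–Stein inequality. For the energies we use a coupling, as in [GKS]. Resample each pair at rate one, using the same uniform variable $U$ in two copies.

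The differences $\Delta_x,\Delta_y$ between the copies become $\vartheta(\Delta_x+\Delta_y)$ and $(1-\vartheta)(\Delta_x+\Delta_y)$. Here $\vartheta$ is a convex combination of $U$ and $1-U$, with weights independent of $U$. Hence $\mathbb E(\vartheta^2+(1-\vartheta)^2)\le2/3$. Since $\sum\Delta_x=0$, summing over pairs gives
$$\frac d{dt}\mathbb E|\Delta|^2\le-\frac{n+1}3\,\mathbb E|\Delta|^2 .$$
Lipschitz seminorms thus decay at rate $(n+1)/6$. By the spectral theorem, the spectral gap is at least this rate, which proves (8.1).

A swap across a bond $b$ changes $\psi$ by at most $2\|(1-\Pi_b)\psi\|$. Bring each pair together by swaps along a path that follows the coordinate directions in order. Each path has length at most $C\ell$, and each bond is used at most $Cn\ell$ times. This gives (8.2).

(b) Let $p_j$ be the density of the sum of $j$ energies under $\mu_\rho$. The marginal on $n'$ sites has density at most $\|p_{n-n'}\|_\infty/p_n(n\rho)$ with respect to $\mu_\rho$. Each $p_j$ is log-concave. For such a density, both its maximum and its value at its mean are comparable to the inverse standard deviation, with absolute constants [Fr].

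(c) We use the equivalence of ensembles [DF]: on a fixed number of sites, the marginal of the shell measure of energy $e$ is within $O(1/n)$ of $\mu_{e/n}$ in total variation, uniformly for $e/n$ in a compact subset of $(0,1)$. Since $\mu_{\rho'}(f)=O((\rho'-\rho)^2)$, the claim follows. ∎

### 8.2. Proof of Proposition 2.2

Let $\mathsf a:\mathbb T\to[0,1]$ be smooth, nonconstant, and zero on an interval. Let $G$ be the flow, for a short time, of the Hamiltonian
$$\sum_x\mathsf a(q_{x,1})E_x+\sum_{b=\{x,y\}}\mathsf a(q_{x,2})\,\mathsf a(q_{y,2})\,(s_x^1s_y^1+s_x^2s_y^2),$$
where the sums run over the sites and bonds of the cube. Assumptions (i)–(iv) are clear. The spins kick the $p$'s, and $A$ passes these kicks on to the $q$'s.

The $q$'s are constant during the collision, so the spins move by a measure preserving map $\Xi_q$. For independent $q$ and $q'$,
$$\mathcal A:=\|f\|^2-\|Kf\|^2=\tfrac12\,\mathbb E\|f\circ\Xi_q-f\circ\Xi_{q'}\|^2 .$$
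With positive probability $\Xi_q$ is the identity. With positive probability only one prescribed term of the Hamiltonian is present, and its coefficient has a density bounded below on some interval. By the group property, the flow of each single term, for any bounded time, changes $f$ by at most $C\mathcal A^{1/2}$.

The first terms rotate the azimuths, so we may assume that $f$ depends only on the energies. By (8.2), it remains to prove $\|(1-\Pi_b)f\|^2\le C\mathcal A$ for each bond.

By the symmetry $E\mapsto1-E$, assume that the bond has total energy $l\le1$. Let $y\in[0,l]$ be the energy of one endpoint, and let $\alpha$ be the difference of the azimuths. In suitable units of time, the flow of the bond conserves $\mathsf v\cos\alpha$ and satisfies
$$\dot y=\mathsf v(y)\sin\alpha,\qquad\mathsf v(y)^2=y(1-y)(l-y)(1-l+y).$$
The function $\mathsf v$ is concave and symmetric about $l/2$. So an orbit starting at $y\le3l/4$ with $\sin\alpha>0$ and $|\cos\alpha|\le1/10$ moves to the right, with speed between $\mathsf v/2$ and $\mathsf v$, until it reaches $3l/4$.

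Let $I_0=[l/4,3l/4]$. Let $I_j=[2^{-j-2}l,2^{-j-1}l]$ for those $j\ge1$ with $2^{-j}\ge1-l$. If $l<1$, add a last interval reaching $0$. For $y\le l/2$ we have $\mathsf v^2\asymp yl(y+1-l)$. Hence every interval is crossed in bounded time, and $\mathsf v\asymp|I_j|$ on all but the last.

Let $f_j$ be the mean of $f$ on $I_j$. Averaging over $\alpha$ and over a bounded time interval gives
$$\frac1l\int_{I_0}|f-f_0|^2+\frac1l\sum_j\int_{I_{j+1}}|f-f_j|^2\le C\mathcal A,$$
where the other energies of the cube are also integrated over. The discrete Hardy inequality
$$\sum_j2^{-j}|f_j-f_0|^2\le C\sum_j2^{-j}|f_{j+1}-f_j|^2$$
then bounds $l^{-1}\int_0^{3l/4}|f-f_0|^2$ by $C\mathcal A$. The remaining quarter of $[0,l]$ is symmetric. This proves (v). ∎
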